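# The Gaussian law for quantum invariants of random 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the SO(3) Witten–Reshetikhin–Turaev invariants of a random 3-manifold, at all odd levels $r\ge5$, are independent standard complex Gaussians. The case of one prime level was conjectured by Dunfield and Wong. More generally, we compute the limiting moments of the invariant of any unitary modular category as weighted counts of Lagrangian algebras. The main step is to prove the conjecture that, in large genus, these algebras account for all vectors fixed by the mapping class group.

## 1 Introduction

A unitary modular category $\mathcal C$ determines a topological quantum field theory (TQFT), and hence a complex number $Z_{\mathcal C}(M)$ for each closed oriented 3-manifold $M$. We study these numbers in the model of Dunfield and Thurston [DT]. There one glues two handlebodies by a random word in the mapping class group, and lets first the length of the word and then the genus tend to infinity.

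Write $Z_r$ for the SO(3) invariant of odd level $r$. Dunfield and Wong [DW] proved that $|Z_r(M)|$ has a Rayleigh distribution when $r\geq 5$ is prime. They conjectured that $Z_r(M)$ is then a standard complex Gaussian, with density $\pi^{-1}e^{-|z|^2}$. We prove this, remove the primality hypothesis, and find the joint law of all the levels.

**1.1 Theorem.** *For a random 3-manifold $M$, the invariants $Z_r(M)$, for all odd $r\ge5$, are distributed as independent standard complex Gaussians.*

In particular, the values of the invariants at any $k$ distinct such levels are dense in $\mathbb C^k$. For one prime level this is due to Wong [Wo].

Theorem 1.1 comes from a formula valid for every $\mathcal C$. Lagrangian algebras are defined in Section 4.1.

**1.2 Theorem.** *Let $\mathcal C$ be a unitary modular category. For $g\ge3$, the expected value of $Z_{\mathcal C}$ on a random Heegaard splitting of genus $g$ converges, as the word length grows, to a number $E_g(\mathcal C)$ independent of the generators. Moreover*
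$$E_g(\mathcal C)=\sum_L\frac1{|\mathrm{Aut}\,L|}+O_{\mathcal C}(2^{-g}),$$
*where $L$ runs over the isomorphism classes of Lagrangian algebras in $\mathcal C$.*

We have $Z_{\mathcal C\boxtimes\mathcal D}=Z_{\mathcal C}Z_{\mathcal D}$ and $Z_{\bar{\mathcal C}}=\overline{Z_{\mathcal C}}$, where $\bar{\mathcal C}$ has the reversed braiding. So Theorem 1.2 gives all mixed moments of all these invariants. We do not claim that the moments determine a limit law for every $\mathcal C$.

For theories without framing anomaly, this formula was predicted in physics by Dymarsky and Shapere [DS1, DS2] and by Barbar [Ba], who identified the weights. The derivation depends on a conjecture about invariant vectors, stated in [Ba, §3.1]. For abelian theories, versions of that statement are known in coding theory [NRS]. For untwisted finite gauge theories, its counterpart is the stable classification of covers of surfaces [DT, §6]. We prove it in general. Below, $\kappa$ is the normalized Gauss sum of $\mathcal C$, and $V_g$ is the Hilbert space of a closed surface of genus $g$.

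**1.3 Theorem.** *Suppose $\kappa=\pm1$, so that the mapping class group acts linearly on $V_g$. For all sufficiently large $g$, the functionals $\psi_L$ attached to the Lagrangian algebras of $\mathcal C$ form a basis of the invariant linear functionals on $V_g$.*

Our proof gives no explicit bound on the genus required.

The argument of [DW] rests on the density of the quantum representations, proved by Larsen and Wang [LW] and recently extended to punctured surfaces by Detcherry, Godfard and Santharoubane [DGS]. Both results need a prime level, as does Roberts' irreducibility theorem [Ro]. For partial results at other levels, see [AF, Ko]. Here density is a consequence instead of an input.

**1.4 Corollary.** *Fix the level, and let $g$ be sufficiently large.*

1. *For any odd $r\ge5$, the SO(3) representation has dense image in $\mathrm{PU}(V_g)$.*
2. *The $\mathrm{SU}(2)_k$ representation is irreducible if $k$ is odd or $k=2$. It has three irreducible summands if $k=10,16,28$, and two otherwise.*

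### 1.5 Outline

Section 2 describes the model and proves two lemmas on random words. Section 3 uses them to control the signature correction in $Z(M)$, which is the obstacle identified in [DW]. Section 4 proves Theorem 1.3 by assembling the coinvariants of all genera into one commutative algebra in $\mathcal C$. Section 5 deduces the other results, and Section 6 treats surface bundles.

## 2 Random words and Heegaard splittings

Let $H$ be a handlebody of genus $g\ge3$ with boundary $\Sigma$. The mapping class group $\Gamma$ of $\Sigma$ is perfect. For $f\in\Gamma$, put $M_f=H\cup_f\bar H$.

Fix a finitely supported probability measure $\mu$ whose support generates $\Gamma$ as a semigroup, such as the uniform measure on some generators and their inverses. Let $w_\ell$ be the product of $\ell$ independent samples from $\mu$. The *distribution for a random 3-manifold* of a finite list of invariants is the weak limit of their joint law on $M_{w_\ell}$, as $\ell\to\infty$ and then $g\to\infty$. Theorem 1.1 refers to every finite list of levels.

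We first show that a fixed mapping class can be hidden in a long word.

**2.1 Lemma.** *Let $f_1,f_2\in\Gamma$. There are an integer $m$ and, for each large $\ell$, a random integer $j\in[\ell/3,2\ell/3]$ with the following property. Given $j$, let $x$ and $y$ be independent random words of lengths $j$ and $\ell-j-m$. Then for $i=1,2$, the total variation distance between the laws of $xf_iy$ and $w_\ell$ tends to $0$.*

*Proof.* Let $d$ be the greatest common divisor of the lengths of words in $\operatorname{supp}\mu$ that represent the identity. Length modulo $d$ defines an epimorphism $\Gamma\to\mathbb Z/d$, so $d=1$. We can therefore represent $f_1$ and $f_2$ by words $u_1,u_2$ of a common length $m$.

Fix $k$ disjoint blocks of $m$ consecutive positions in the middle third of a word of length $\ell$, where $k\to\infty$ with $\ell$. Take a random word, choose one block uniformly, and overwrite it by $u_i$. The new law on words has density $X_i/\mathbb EX_i$ with respect to the old, where $X_i$ counts the blocks that spell $u_i$. Since $X_i$ is binomial with $k$ trials and fixed positive success probability, this density tends to $1$ in $L^1$. ∎

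Let $t$ be a Dehn twist on a nonseparating curve. We set $|H_1(M)|=0$ when $H_1(M;\mathbb Z)$ is infinite.

**2.2 Lemma.** *For $x,y\in\Gamma$ there are integers $h_0,h_1$ with $|H_1(M_{xt^ny})|=|h_0+nh_1|$ for all $n\in\mathbb Z$. Given $\epsilon>0$, there is an $n_0$ such that*
$$P\{0<|h_0|<n_0|h_1|\}>1-\epsilon$$
*whenever $x$ and $y$ are independent random words, both sufficiently long. In particular, $P\{b_1(M_{w_\ell})=0\}\to1$.*

*Proof.* Let $\xi_0\in\bigwedge^gH_1(\Sigma;\mathbb Z)$ be the product of the meridians of $H$, so that $|H_1(M_f)|=|\xi_0\wedge f\xi_0|$. The $\mathrm{Sp}(2g,\mathbb R)$-orbit of $\xi_0$ spans an irreducible representation $W$, on which the wedge pairing is nondegenerate. On $W$ we have $t=1+T$ with $T\ne0$ and $T^2=0$. Put $\xi=x^{-1}\xi_0$ and $\eta=y\xi_0$. The first claim holds with $h_0=\xi\wedge\eta$ and $h_1=\xi\wedge T\eta$.

By Zariski density, $\mathrm{Sp}(2g,\mathbb Z)$ acts strongly irreducibly on $W$. The action is proximal, since a block sum of $g$ hyperbolic $2\times2$ matrices has a simple dominant eigenvalue on $W$. For a strongly irreducible proximal walk, the image of any point of $\mathbb P(W)$ converges in law to the unique stationary measure, and this measure vanishes on hyperplanes [BL, Chapter III].

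Hence $([\xi],[\eta])$ converges in law to a product of two such measures. By Fubini's theorem, the nonzero bilinear forms $\xi\wedge\eta$ and $\xi\wedge T\eta$ vanish only on null sets. So the open set $\{0<|\xi\wedge\eta|<n_0|\xi\wedge T\eta|\}$ has limiting measure greater than $1-\epsilon$ for large $n_0$. The portmanteau theorem completes the proof. ∎

## 3 Quantum invariants and their phases

Our reference for the TQFT is [Tu, Chapters II and IV]. The letters $a,b$ range over the simple objects of $\mathcal C$. These have dimensions $d_a>0$ and twists $\theta_a$, and the twists are roots of unity. Put
$$D=\Big(\sum_a d_a^2\Big)^{1/2},\qquad\kappa=D^{-1}\sum_a d_a^2\theta_a,$$
so that $|\kappa|=1$. If $M$ is surgery on a framed link $J$ with $|J|$ components and signature $\sigma(J)$, then
$$Z(M)=\kappa^{-\sigma(J)}D^{-1-|J|}\langle J\rangle,\tag{3.1}$$
where $\langle J\rangle$ is the evaluation of $J$ colored by $\sum d_a a$. Thus $Z(S^1\times S^2)=1$, as in [DW].

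### 3.2 Skein spaces

Here any genus is allowed. Write $H=S_g\times[0,1]$, where $S_g$ is a square with a column of $g$ holes near its right side. Let $\delta\subset\Sigma$ be the disc lying over the other three sides. We use three families of curves on $\Sigma$:

- $\alpha_i$ bounds the disc over the horizontal arc from hole $i$ to the right side;
- $\beta_i$ runs around hole $i$;
- $\gamma_i$ bounds the disc over the arc from hole $i$ to hole $i+1$.

By Lickorish's theorem, the twists on these curves generate $\Gamma$.

Let $\mathbb H=\bigoplus_aa^*\otimes a$, and let $u\colon\mathbf 1\to\mathbb H$ be the inclusion of the summand $a=\mathbf 1$. Consider ribbon graphs in $H$, drawn as diagrams on $S_g$, with input $X$ at the bottom and output $Y$ at the top. Fusing the strands through each $\alpha_i$ identifies their skein space with $\mathrm{Hom}(X,Y\otimes\mathbb H^{\otimes g})$. This is the TQFT space of $\Sigma$ with the corresponding marked points in $\delta$. In particular $V_g=\mathrm{Hom}(\mathbf 1,\mathbb H^{\otimes g})$, and the empty graph is $v=u^{\otimes g}$.

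Evaluating $Z$ on the double of $H$ makes these spaces Hilbert spaces. The summands of $V_g$ indexed by $(a_1,\dots,a_g)$ are orthogonal, and on each of them
$$\langle x,y\rangle=D^{g-1}(d_{a_1}\cdots d_{a_g})^{-1}\,y^\dagger x.\tag{3.3}$$
Inserting a ribbon graph in a collar of $\Sigma$ is adjoint to inserting its mirror image.

Let $W_b(c)$ be the insertion of a curve $c\subset\Sigma\setminus\delta$ with color $b$ and the surface framing. The Dehn twist on $c$, with suitable handedness, acts by the unitary operator
$$\rho(t_c)=\kappa D^{-1}\sum_bd_b\theta_b^{-1}W_b(c).\tag{3.4}$$
For $\alpha_i$ this applies $\theta_{a_i}$, and for $\gamma_i$ it applies $\theta_{a_i\otimes a_{i+1}^*}$. In general $\rho$ is projective, and $|Z(M_f)|=|\langle\rho(f)v,v\rangle|\le D^{g-1}$.

When $\kappa=\pm1$, Turaev's TQFT for the square root $\kappa D$ of $\sum d_a^2$ has no anomaly. So (3.4) defines a linear representation, in which diffeomorphisms of $H$ act by moving graphs. The closed invariant of this TQFT is $\kappa^{1+b_1}Z$, whence
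$$Z(M_f)=\kappa^{g+b_1(M_f)}\langle\rho(f)v,v\rangle.\tag{3.5}$$
In this case let $\Pi$ be the orthogonal projection onto the $\Gamma$-invariant vectors of $V_g$.

**3.6 Proposition.** *Fix $g\ge3$. As $\ell\to\infty$, the mean of $Z(M_{w_\ell})$ tends to $\kappa^g\|\Pi v\|^2$ if $\kappa=\pm1$, and to $0$ otherwise.*

*Proof.* Suppose $\kappa=\pm1$, and consider the contraction $\rho(\mu)=\sum\mu(f)\rho(f)$. By strict convexity, an eigenvector whose eigenvalue has modulus one is an eigenvector, with the same eigenvalue, of each $\rho(f)$ with $\mu(f)>0$. Since $\Gamma$ is perfect, such a vector is invariant. Hence $\rho(\mu)^\ell\to\Pi$, and the claim follows from (3.5) and Lemma 2.2.

Now suppose $\kappa^2\ne1$. Given $\epsilon$, take $n_0$ from Lemma 2.2, and choose $n\ge n_0$ with $\theta_a^n=1$ for all $a$. Consider $x,y$ with $0<|h_0|<n|h_1|$.

Present $M_{xy}$ by a link whose linking matrix is $B$, so that $|\det B|=|h_0|$. Adjoin the twisting curve with its surface framing, together with a meridian of that curve with framing $k$. With the appropriate handedness of $t$, this presents $M_{xt^ky}$. The new linking matrix is congruent, by a rational matrix of determinant one, to
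$$B\oplus\begin{pmatrix}\lambda&1\\1&k\end{pmatrix},$$
where $\lambda$ does not depend on $k$. Thus $|h_0||k\lambda-1|=|h_0+kh_1|$ for all $k$, and so $n|\lambda|=n|h_1/h_0|>1$.

The signatures for $k=n$ and $k=-n$ therefore differ by exactly $2$, whichever sign $\lambda$ has. The colored evaluations agree by the choice of $n$. So (3.1) gives
$$Z(M_{xt^{-n}y})=\kappa^2Z(M_{xt^ny}).$$
Apply Lemma 2.1 to $t^n$ and $t^{-n}$. Since $|Z|\le D^{g-1}$, we obtain
$$\limsup_{\ell\to\infty}\big|(1-\kappa^2)\,\mathbb EZ(M_{w_\ell})\big|\le2D^{g-1}\epsilon.$$
As $\epsilon$ was arbitrary, the mean tends to $0$. ∎

## 4 Invariant vectors in large genus

### 4.1 Étale algebras

An algebra in $\mathcal C$ is *separable* if its multiplication splits as a bimodule map. This is equivalent to semisimplicity of its category of modules [DMNO, Proposition 2.7]. An algebra $B$ is *étale* if it is commutative and separable, and *connected* if $\mathrm{Hom}(\mathbf 1,B)=\mathbb C$. Every étale algebra is a finite product of connected ones. A *Lagrangian algebra* is a connected étale algebra of dimension $D$.

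We use the following facts about a connected étale algebra $B$.

**(a)** Up to isomorphism, $B$ is a Q-system [CGGH]. That is, its unit $\iota$ is an isometry, its multiplication satisfies $mm^\dagger=\dim B$, the map $m^\dagger$ is a bimodule map, and $(\iota^\dagger m,m^\dagger\iota)$ is a standard self-duality. Commutativity then gives $\theta_B=1$.

**(b)** The modules form a spherical fusion category $\mathcal C_B$, with dimensions $d_N=\dim N/\dim B$. The functor $F(X)=X\otimes B$ is monoidal, and $\mathrm{Hom}_B(F(X),N)=\mathrm{Hom}(X,N)$. A module is *local* exactly when its twist is a module map. Local modules form a modular category $\mathcal C_B^0$ with global dimension $(D/\dim B)^2$ and the same $\kappa$. Connected étale algebras in $\mathcal C_B^0$ are connected étale in $\mathcal C$. See [KO] and [DMNO, §3].

**(c)** If $B$ is Lagrangian, then $\kappa=1$ and $\mathcal C$ is the Drinfeld center of $\mathcal C_B$ [DMNO, §4]. For a simple module $N$, the trace of $\theta_N$ in $\mathcal C$ is $D$ if $N\cong B$, and $0$ otherwise. This is the formula for the first Frobenius–Schur indicator [NS, Theorem 4.1].

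For the rest of this section, assume $\kappa=\pm1$.

Let $\mathcal E$ be a set of isomorphism classes of simple $B$-modules. Let $e$ be the natural projection of each module onto its isotypic components in $\mathcal E$, and write $e_a$ for its value on $F(a)$. Regard $e_a$ as a map $a\to a\otimes B$, and bend it to a map $\pi_a\colon a^*\otimes a\to B$. Applying $\bigoplus\pi_a$ to each factor and multiplying gives a map $\mathbb H^{\otimes g}\to B$, and hence a functional
$$\psi_{B,\mathcal E}\colon V_g\to\mathrm{Hom}(\mathbf 1,B)=\mathbb C.$$
By naturality of $e$, this functional evaluates any diagram in $\mathcal C_B$, after inserting $e$ on the bundle of strands through each $\alpha_i$.

For a Lagrangian algebra $L$, put $\psi_L=\psi_{L,\{L\}}$. Note that $\psi_L(v)=1$. The next lemma is familiar from conformal field theory, and the computation after it is essentially Barbar's [Ba, §4]. We prove both in our normalization.

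**4.2 Lemma.** *The functional $\psi_L$ is $\Gamma$-invariant.*

*Proof.* A module map $F(X)\to L$ is induced by a map $X\to L$, and $\theta_L=1$. Hence $e\circ F(\theta_X)=e$ on $F(X)$. This gives invariance under the twist on $\alpha_i$. It also handles $\gamma_i$, because $\mathrm{ev}\circ(1\otimes e)=\mathrm{ev}\circ(e\otimes e)$ and $e\otimes e=(e\otimes e)\circ e$.

By (3.4), twisting on $\beta_i$ replaces the inserted map $e_N$ by
$$D^{-1}\sum_bd_b\theta_b^{-1}\,\mathrm{ptr}_{F(b)}\big(e_{F(b)\otimes N}\big),$$
where $\mathrm{ptr}$ is the partial trace in $\mathcal C_L$. This expression is natural in $N$. For simple $N$ it is the scalar
$$(Dd_N)^{-1}\sum_bd_b\theta_b^{-1}\dim\mathrm{Hom}(b,N^*)=(Dd_N)^{-1}\,\overline{\mathrm{tr}\,\theta_{N^*}}.$$
By (c), this equals $e_N$. ∎

**4.3 Lemma.** *For Lagrangian algebras $K$ and $L$, the inner product $\langle\psi_L,\psi_K\rangle$ in $V_g^*$ is the number of algebra isomorphisms $K\to L$, plus $O(2^{-g})$.*

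*Proof.* Normalize both algebras as in (a). The space $Q=\mathrm{Hom}(K,L)$ is a commutative algebra under $f*f'=m_L(f\otimes f')m_K^\dagger$. Put $\varepsilon(f)=\iota_L^\dagger f\iota_K$, and let $\bar f$ be the transpose of $f^\dagger$. Then $\varepsilon(\bar f*f')=\mathrm{tr}(f^\dagger f')$.

Let $s_i\colon a\to L$ be a maximal family of isometries with orthogonal ranges. The module maps $\hat s_i=m_L(s_i\otimes1)$ satisfy $\hat s_i\hat s_j^\dagger=\delta_{ij}d_a$. So $e_a=d_a^{-1}\sum\hat s_i^\dagger\hat s_i$, and bending gives
$$\pi_a^L=d_a^{-1}\sum_i m_L(\bar s_i\otimes s_i).$$
Choose $s_j'\colon a\to K$ likewise. As $a,i,j$ vary, the maps $f=d_a^{-1/2}s_is_j'^\dagger$ form an orthonormal basis of $Q$ for the trace. From (3.3) we get
$$\langle\psi_L,\psi_K\rangle=D^{1-g}\varepsilon(\omega^{*g}),\qquad\text{where}\quad\omega=\sum_ad_a\pi_a^L(\pi_a^K)^\dagger=\sum_f\bar f*f.$$

The formula $\Phi(f)=(m_L\otimes1)(1\otimes f\otimes1)(1\otimes m_K^\dagger)$ defines an algebra map from $Q$ to the bimodule endomorphisms of $L\otimes K$. It is bijective, as one sees by restricting to $\iota_L\otimes\iota_K$. Hence $Q$ is semisimple.

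The element $\omega$ is a sum over dual bases for the form $\varepsilon(\cdot*\cdot)$. Computing it with the minimal idempotents $p$ of $Q$ gives $\omega=\sum p/\varepsilon(p)$. By connectedness, the partial traces of $m_L$ and $m_K^\dagger$ are $D\iota_L^\dagger$ and $D\iota_K$. So the image $N_p$ of $\Phi(p)$ has dimension $\mathrm{tr}\,\Phi(p)=D^2\varepsilon(p)$. Therefore
$$\langle\psi_L,\psi_K\rangle=\sum_p(\dim N_p/D)^{1-g}.$$

The $N_p$ are the simple quotients of $L\otimes K$, each occurring once since $Q$ is commutative. Each contains $\mathbf 1$, and so contains $L$ as a left submodule. Nonzero left $L$-modules have dimension at least $D$. Thus either $\dim N_p\ge2D$, or $N_p\cong L$ as a left module.

Bimodules of the second kind correspond bijectively to algebra maps $K\to L$, and all of them are quotients of $L\otimes K$. Each such algebra map is an isomorphism, because $K$ is a simple $K$-module and $\dim K=\dim L$. ∎

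### 4.4 The stable algebra

We now show that there are no other invariant functionals. Let $\Gamma_{g,1}$ be the mapping class group of $\Sigma$ relative to $\delta$. Its action on $\mathrm{Hom}(X,Y\otimes\mathbb H^{\otimes g})$ commutes with inserting graphs near $\delta$, so it comes from an action on $\mathbb H^{\otimes g}$. Let $R_g\in\mathcal C$ be the object of coinvariants. Then $\mathrm{Hom}(\mathbf 1,R_g)$ is dual to the space of invariant functionals on $V_g$.

Boundary connected sum is equivariant for $\Gamma_{g,1}\times\Gamma_{h,1}\to\Gamma_{g+h,1}$, so it gives associative products $R_g\otimes R_h\to R_{g+h}$. They are commutative, because the braiding of $\mathbb H^{\otimes g}$ with $\mathbb H^{\otimes h}$ is induced by moving one group of handles around the other. This construction is modeled on the ring of components of Hurwitz spaces [EVW].

The next lemma replaces the pigeonhole argument of [DT, Proposition 6.16] by positivity. A spanning property of this kind for SO(3) at prime level is deduced from density in [DGS].

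**4.5 Lemma.** *If $g\ge D^2$, multiplication by $u$ maps $R_{g-1}$ onto $R_g$.*

*Proof.* It suffices to show that, for every $X$, the $\Gamma_{g,1}$-translates of the summand $a_g=\mathbf 1$ span $\mathrm{Hom}(X,\mathbb H^{\otimes g})$. The orthogonal projection onto this summand is $D^{-2}\sum d_aW_a(\alpha_g)$.

Suppose the span has a nonzero orthogonal complement. Let $\varphi(T)$ be the normalized trace of the compression of an operator $T$ to that complement. Then $\varphi$ is a state invariant under conjugation by $\Gamma_{g,1}$. So $n_a=\varphi(W_a(c))$ is the same for all oriented nonseparating curves $c$. We have $n_{\mathbf 1}=1$ and $\sum d_an_a=0$.

On the face $S_g\times\{1\}$, choose a point on each side of the column of holes. Join them by arcs $k_0,\dots,k_g$ with disjoint interiors and common tangent directions at their ends, with one hole between each consecutive pair. Let $U_i$ insert $k_i$ into the collar with color $a$, creating two marked points. Then $U_i^\dagger U_i=d_a$.

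For $i\ne j$, the operator $U_j^\dagger U_i$ inserts the nonseparating curve $k_i\cup k_j$. Its framing is the surface framing. Indeed, $k_i$ lies on the same side of $k_j$ at both ends, so the two half twists at the ends cancel, just as they do for parallel arcs. With $U=\sum U_i$, it follows that
$$0\le\varphi(U^\dagger U)=(g+1)d_a+g(g+1)n_a.$$
Thus $n_a\ge-d_a/g$, and $\sum d_an_a\ge1-(D^2-1)/g>0$. This is a contradiction. ∎

Objects of $\mathcal C$ have finite length, so the maps of Lemma 4.5 are eventually isomorphisms. Their direct limit $A$ is therefore a commutative algebra in $\mathcal C$, possibly zero, and $R_g\cong A$ for large $g$.

The canonical map $\mathbb H\to A$ sends $u$ to the unit. Its components $\pi_a\colon a^*\otimes a\to A$ generate $A$, and its $g$-fold product $\mathbb H^{\otimes g}\to A$ is $\Gamma_{g,1}$-invariant for every $g$. Bend $\pi_a$ to obtain an endomorphism $e_a$ of the module $a\otimes A$.

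**4.6 Lemma.** *We have $e_a^2=e_a$. Moreover $fe_a=e_bf$ for every module map $f\colon a\otimes A\to b\otimes A$.*

*Proof.* A diagram on $S_g$ from $a$ to $b$ gives a map $a\to b\otimes\mathbb H^{\otimes g}\to b\otimes A$, and hence a module map. Every module map arises this way, and composition corresponds to stacking squares. The map $e_a$ is represented by a single strand with one hole to its left.

By the definition of $A$, the module map is unchanged by diffeomorphisms of $H$ fixing $\delta$. It is also unchanged by attaching an empty 1-handle anywhere on $\Sigma\setminus\delta$, since its feet can be slid to the position that represents $u$.

The diagram for $e_a^2$ has two holes to the left of the strand. The strip between them is an empty 1-handle, and removing it leaves the diagram for $e_a$.

The diagrams for $fe_a$ and $e_bf$ each consist of a diagram for $f$ with one extra hole in the leftmost region. Moving that hole along the left side of the square carries one to the other. ∎

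**4.7 Lemma.** *The algebra $A$ is étale.*

*Proof.* We first find a nilpotent ideal with separable quotient. This holds in greater generality [CST], but positivity of the dimensions allows a short argument.

Let $X=\bigoplus a$ and $E=\mathrm{End}_A(X\otimes A)=\mathrm{Hom}(X,X\otimes A)$. Since $X\otimes A$ is a projective generator, $A$-modules are equivalent to $E$-modules. For an ideal $I\subset A$, put $E_I=\mathrm{Hom}(X,X\otimes I)$, which vanishes only if $I=0$. We have $E_IE_{I'}=E_{II'}$. This is because a map $X\to X\otimes II'$ lifts to $X\otimes I\otimes I'$, and $X\otimes I$ is a sum of summands of $X$.

Let $\tau\colon A\to\mathbf 1$ be the partial trace of the multiplication $m$. Let $I$ be the kernel of the pairing $\tau m$, which is an ideal. For $f,f'\colon X\to X\otimes A$, the trace in $\mathcal C$ of their product in $E$ is
$$\mathrm{tr}_X\big((1\otimes\tau m)(f'\otimes1)f\big).$$
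So the radical of the trace form on $E$ is $E_I$. As all $d_a$ are positive, an endomorphism in $\mathcal C$ is nilpotent exactly when all its positive powers have trace zero. Hence $E_I$ is the Jacobson radical of $E$. It follows that $I$ is nilpotent. Also $E/E_I$ is semisimple, so $A/I$ is separable.

It remains to show that $I=0$. The surjection $A/I^2\to A/I$ has an algebra section, by Wedderburn's argument. Namely, the multiplicative defect of any section in $\mathcal C$ is a Hochschild 2-cocycle with values in $I/I^2$, and it is a coboundary because $A/I$ is a projective bimodule. Let $\phi$ be the resulting algebra endomorphism of $A/I^2$. It kills $I/I^2$ and is the identity modulo $I$.

Work in the ring $\mathrm{Hom}(a,a\otimes A/I^2)$. By Lemma 4.6, $e_a$ is a central idempotent there. So $e_a$ and $\phi(e_a)$ are commuting idempotents with nilpotent difference, and hence are equal. Thus $\phi$ fixes the generators $\pi_a$, and is the identity. This gives $I=I^2$, and so $I=0$. ∎

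Let $B$ be a connected factor of $A$. By Lemma 4.6, the $e_a$ define a central idempotent of $\mathrm{End}_B(\bigoplus F(a))$. They are therefore the projections belonging to some set $\mathcal E$ of simple $B$-modules. The corresponding coordinate on $\mathrm{Hom}(\mathbf 1,A)$ pulls back to $\psi_{B,\mathcal E}$ on $V_g$.

**4.8 Lemma.** *There is a Lagrangian algebra $L$ such that $\psi_{B,\mathcal E}=\psi_L$ in every genus.*

*Proof.* We use the invariance of $\mathbb H^{\otimes g}\to B$ under each kind of twist.

The curve $\alpha_1$ gives $\theta_ae_a=e_a$. If $N\in\mathcal E$ contains $a$, then $e_a\ne0$, so $\theta_a=1$. Hence $\theta_N=1$, and $N$ is local.

The curve $\gamma_1$ in genus two gives, after bending the two outer strands,
$$(e_a\otimes e_b^*)\circ F(\theta_{a\otimes b^*})=e_a\otimes e_b^*$$
in $\mathcal C_B$. Given $N,N'\in\mathcal E$, choose $a,b$ with $N\subset F(a)$ and $N'\subset F(b)$. The projection $q\colon F(a\otimes b^*)\to N\otimes_BN'^*$ then satisfies $qF(\theta_{a\otimes b^*})=q$. By naturality, the twist of $N\otimes_BN'^*$ is the identity on $q(a\otimes b^*)$. This subobject generates the module, and the twist is a module map, so the twist is trivial. Hence $N$ has trivial double braiding with $N'^*$, and so also with $N'$.

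It follows that the fusion subcategory $\mathcal T\subset\mathcal C_B^0$ generated by $\mathcal E$ is symmetric with trivial twist. In a modular category, the dimensions of a fusion subcategory and its centralizer multiply to the global dimension [Mü]. Therefore $\dim\mathcal T\le D/\dim B$.

Finally, apply the twist on $\beta_1$ to the empty graph in genus one. By (3.4),
$$1=\kappa D^{-1}\sum_bd_b\theta_b^{-1}\,\mathrm{tr}_{\mathcal C_B}(e_b)=\kappa D^{-1}\sum_{N\in\mathcal E}d_N\dim N=\kappa\,\frac{\dim B}{D}\sum_{N\in\mathcal E}d_N^2.$$
So $\kappa=1$, the set $\mathcal E$ consists of all the simple objects of $\mathcal T$, and $\dim\mathcal T=D/\dim B$.

A symmetric fusion category with trivial twist and positive dimensions is $\mathrm{Rep}(G)$ for a finite group $G$ [De]. Let $L\in\mathcal T$ be the algebra of functions on $G$. By (b), it is a connected étale algebra in $\mathcal C$ of dimension $|G|\dim B=D$. So it is Lagrangian.

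For a simple $B$-module $N$, the space $\mathrm{Hom}_L(N\otimes_BL,L)=\mathrm{Hom}_B(N,L)$ has dimension $d_N$ if $N\in\mathcal E$, and is zero otherwise. Also $N\otimes_BL$ has dimension $d_N$ in $\mathcal C_L$. So it is a sum of copies of $L$ in the first case, and has no such summand in the second. Extension of scalars therefore takes the projections for $(B,\mathcal E)$ to those for $(L,\{L\})$, and the two functionals agree. ∎

*Proof of Theorem 1.3.* For large $g$ we have $R_g\cong A$. By Lemmas 4.7 and 4.8, the space of invariant functionals has dimension independent of $g$ and is spanned by functionals $\psi_L$. By Lemmas 4.2 and 4.3, any finite set of nonisomorphic Lagrangian algebras gives linearly independent invariant functionals once $g$ is large. So there are finitely many such algebras, and their functionals form a basis. ∎

## 5 Distribution of $Z(M)$

*Proof of Theorem 1.2.* The limit $E_g(\mathcal C)$ exists and is independent of $\mu$ by Proposition 3.6.

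If $\kappa\ne1$, there are no Lagrangian algebras. In that case $E_g(\mathcal C)=0$ for large $g$, by Proposition 3.6 and, when $\kappa=-1$, Theorem 1.3.

If $\kappa=1$, let $G_g$ be the Gram matrix of the basis $\psi_L$. Since $\psi_L(v)=1$ for all $L$, the number $\|\Pi v\|^2$ is the sum of the entries of $G_g^{-1}$. By Lemma 4.3, $G_g=\mathrm{diag}(|\mathrm{Aut}\,L|)+O(2^{-g})$, and the formula follows. ∎

Let $\mathcal C_r$ be the SO(3) category of odd level $r\ge5$. It is the subcategory of $\mathrm{SU}(2)_{r-2}$ with labels $0,2,\dots,r-3$.

**5.1 Proposition.** *Let $\mathcal D$ be a finite product with $j_r$ factors $\mathcal C_r$ and $k_r$ factors $\bar{\mathcal C}_r$ for each odd $r\geq 5$. If $j_r=k_r$ for all $r$, then $\mathcal D$ has exactly $\prod_rk_r!$ Lagrangian algebras, each with trivial automorphism group. Otherwise it has none.*

*Proof.* We begin with the individual factors. The dimensions $\sin((a+1)\pi/r)/\sin(\pi/r)$ of the labels of $\mathcal C_r$ are distinct. For $a\ne0$, the object $a\otimes a^*$ contains the label $2$, which generates $\mathcal C_r$. So $\mathcal C_r$ has no proper nontrivial fusion subcategory. It has no nontrivial connected étale algebra either, since $\mathrm{SU}(2)_k$ has none for odd $k$ [KO, §6].

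We use [DNO, Theorem 3.6], which describes every connected étale algebra in a product $\mathcal A\boxtimes\mathcal B$. The data are connected étale algebras $B_1\in\mathcal A$ and $B_2\in\mathcal B$, and a braid-reversing equivalence $\phi$ between fusion subcategories of $\mathcal A^0_{B_1}$ and $\mathcal B^0_{B_2}$. The algebra is the canonical algebra $\bigoplus a^*\boxtimes\phi(a)$ over $B_1\boxtimes B_2$.

We claim that every connected étale algebra in $\mathcal D$ is obtained by matching some of the factors in pairs and taking the product of Lagrangian algebras $\bigoplus a^*\boxtimes\phi(a)$, one for each pair. Induct on the number of factors, with $\mathcal A$ the first factor. Then $B_1=\mathbf 1$, and $\mathcal B_{B_2}^0$ is the product of the factors left unmatched by $B_2$. The domain of $\phi$ is either trivial, in which case we are done, or all of $\mathcal A$.

In the latter case, take a nontrivial simple object $x$ in the image of $\phi$. Then $x\otimes x^*$ contains the label $2$ of some unmatched factor, so the image contains that factor. As the image has no proper nontrivial fusion subcategory, it equals that factor. This proves the claim. By dimension, the algebra is Lagrangian exactly when every factor is matched.

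An equivalence between two factors forces their levels to agree, and it fixes each label because the dimensions are distinct. The twist $e^{4\pi i/r}$ of the label $2$ is not real. So $\mathcal C_r$ can be matched only with $\bar{\mathcal C}_r$.

Lagrangian algebras in $\mathcal C\boxtimes\bar{\mathcal C}$ correspond bijectively to indecomposable module categories over $\mathcal C$ [DMNO, Proposition 4.8]. For $\mathrm{SU}(2)_k$, these correspond to the ADE diagrams with Coxeter number $k+2$ [Os]. So for odd $k$ only the regular module category occurs. Now $\mathrm{SU}(2)_{r-2}=\mathcal C_r\boxtimes\mathcal S$, where $\mathcal S$ has two simple objects. If $\mathcal M$ is indecomposable over $\mathcal C_r$, then $\mathcal M\boxtimes\mathcal S$ is regular, and restricting to $\mathcal C_r$ shows that $\mathcal M$ is regular. Each allowed pair therefore carries exactly one Lagrangian algebra. Distinct matchings give distinct underlying objects, and the count follows.

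Finally, an automorphism of $\bigoplus a^*\boxtimes a$ scales the summands by numbers $\chi(a)$, with $\chi(a)\chi(b)=\chi(c)$ whenever $c\subset a\otimes b$. Since $2\subset2\otimes2$, we get $\chi(2)=1$, and hence $\chi=1$. An automorphism of the product algebra preserves each of these generating subalgebras, so it is trivial. ∎

*Proof of Theorem 1.1.* Fix finitely many levels. In a fixed genus $g\ge3$ the invariants are bounded, and all their mixed moments converge as $\ell\to\infty$ by Theorem 1.2. So their joint law converges to a measure $\nu_g$ independent of the generators. By Theorem 1.2 and Proposition 5.1,
$$\lim_{g\to\infty}\int\prod_rz_r^{j_r}\bar z_r^{k_r}\,d\nu_g=\prod_r\delta_{j_rk_r}\,k_r!.$$
These are the moments of independent standard complex Gaussians. That law is determined by its moments, so $\nu_g$ converges to it weakly. ∎

*Proof of Corollary 1.4.* The representation associated to $(\mathcal C\boxtimes\bar{\mathcal C})^{\boxtimes n}$ is $(V_g\otimes V_g^*)^{\otimes n}$.

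For $n=1$, Theorem 1.3 says that the dimension of the commutant of $\rho$ is the number of indecomposable module categories over $\mathcal C$. The ADE list gives the numbers in (2). They are less than four, so the commutant is commutative and they count the irreducible summands.

For (1) we use Larsen's fourth moment criterion. By Proposition 5.1 with $j_r=k_r=2$, the commutant of $\Gamma$ on $V_g\otimes V_g^*$ has dimension two. So $\mathfrak{sl}(V_g)$ is irreducible. The complexified Lie algebra of the closure of $\rho(\Gamma)$ in $\mathrm{PU}(V_g)$ is an invariant subspace of it. This subspace is nonzero, because the image is infinite [Fu]. Hence the closure is all of $\mathrm{PU}(V_g)$. ∎

**5.2 Remark.** The motivation in [DW] was the lower bound on Heegaard genus that comes from $|Z(M)|\le D^{g-1}$. It certifies genus $g$ only when $|Z(M)|>D^{g-2}$. By Theorem 1.2 and Markov's inequality, the limiting probability of this is $O(D^{-2kg})$ for every $k$. So for any unitary modular category, it decays faster than every exponential in $g$.

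## 6 Random mapping tori

Replacing $M_f$ by the mapping torus $MT_f$ gives a model of random surface bundles. At prime level, [DW] found the Rayleigh law in this model as well. In general the moments count Lagrangian algebras without weights, as anticipated for abelian theories in [DS2].

**6.1 Theorem.** *For every unitary modular category $\mathcal C$ and all sufficiently large $g$, the limit of $\mathbb E|Z_{\mathcal C}(MT_{w_\ell})|^2$ as $\ell\to\infty$ is the number of Lagrangian algebras in $\mathcal C\boxtimes\bar{\mathcal C}$. For a random surface bundle, the variables $|Z_r|$ with $r\ge5$ odd are independent, and $P\{|Z_r|\ge x\}=e^{-x^2}$ for $x\geq 0$.*

*Proof.* We have $|Z(MT_f)|^2=|\mathrm{tr}\,\rho(f)|^2$, which is the trace of $f$ in the representation for $\mathcal C\boxtimes\bar{\mathcal C}$. As in Proposition 3.6, its mean tends to $\mathrm{tr}\,\Pi$. Theorem 1.3 now gives the first claim.

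Apply this to products of the $\mathcal C_r$. By Proposition 5.1, the limiting mean of $\prod|Z_r|^{2k_r}$ is $\prod k_r!$ for large $g$. These are the moments of independent exponential variables of mean one, and the method of moments applies as before. ∎

The two models do not agree for every TQFT. For $\mathcal C=\mathrm{SU}(2)_k$ with $k$ odd, the only Lagrangian algebra in $\mathcal C\boxtimes\bar{\mathcal C}$ has two automorphisms, given by $\chi(a)=(\pm1)^a$. So the mean of $|Z|^2$ tends to $1$ for random bundles, but to $1/2$ for random Heegaard splittings.

## Bibliography

[AF] J. E. Andersen, J. Fjelstad, *Reducibility of quantum representations of mapping class groups*, Lett. Math. Phys. 91 (2010).

[Ba] A. Barbar, *Automorphism-weighted ensembles from TQFT gravity*, arXiv:2511.04311.

[BL] P. Bougerol, J. Lacroix, *Products of random matrices with applications to Schrödinger operators*, Birkhäuser (1985).

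[CGGH] S. Carpi, T. Gaudio, L. Giorgetti, R. Hillier, *Haploid algebras in $C^*$-tensor categories and the Schellekens list*, Comm. Math. Phys. 402 (2023).

[CST] K. Coulembier, M. Stroiński, D. Tubbenhauer, *Simple algebras and exact module categories*, arXiv:2501.06629.

[De] P. Deligne, *Catégories tannakiennes*, The Grothendieck Festschrift II, Birkhäuser (1990).

[DGS] R. Detcherry, P. Godfard, R. Santharoubane, *On the density and surjectivity of SO(3)-Witten–Reshetikhin–Turaev quantum representations*, arXiv:2607.09633.

[DMNO] A. Davydov, M. Müger, D. Nikshych, V. Ostrik, *The Witt group of non-degenerate braided fusion categories*, J. Reine Angew. Math. 677 (2013).

[DNO] A. Davydov, D. Nikshych, V. Ostrik, *On the structure of the Witt group of braided fusion categories*, Selecta Math. 19 (2013).

[DS1] A. Dymarsky, A. Shapere, *TQFT gravity and ensemble holography*, JHEP 02 (2025) 091.

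[DS2] A. Dymarsky, A. Shapere, *Mass formula for topological boundary conditions from TQFT gravity*, arXiv:2602.00224.

[DT] N. Dunfield, W. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006).

[DW] N. Dunfield, H. Wong, *Quantum invariants of random 3-manifolds*, Algebr. Geom. Topol. 11 (2011); arXiv:1009.1653.

[EVW] J. Ellenberg, A. Venkatesh, C. Westerland, *Homological stability for Hurwitz spaces and the Cohen–Lenstra conjecture over function fields*, Ann. of Math. 183 (2016).

[Fu] L. Funar, *On the TQFT representations of the mapping class groups*, Pacific J. Math. 188 (1999).

[KO] A. Kirillov Jr., V. Ostrik, *On a q-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories*, Adv. Math. 171 (2002).

[Ko] J. Korinman, *Decomposition of some Witten–Reshetikhin–Turaev representations into irreducible factors*, arXiv:1406.4389.

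[LW] M. Larsen, Z. Wang, *Density of the SO(3) TQFT representation of mapping class groups*, Comm. Math. Phys. 260 (2005).

[Mü] M. Müger, *On the structure of modular categories*, Proc. London Math. Soc. 87 (2003).

[NRS] G. Nebe, E. Rains, N. Sloane, *Self-dual codes and invariant theory*, Springer (2006).

[NS] S.-H. Ng, P. Schauenburg, *Frobenius–Schur indicators and exponents of spherical categories*, Adv. Math. 211 (2007).

[Os] V. Ostrik, *Module categories, weak Hopf algebras and modular invariants*, Transform. Groups 8 (2003).

[Ro] J. Roberts, *Irreducibility of some quantum representations of mapping class groups*, J. Knot Theory Ramifications 10 (2001).

[Tu] V. Turaev, *Quantum invariants of knots and 3-manifolds*, de Gruyter (1994).

[Wo] H. Wong, *SO(3) quantum invariants are dense*, Math. Proc. Cambridge Philos. Soc. 148 (2010).
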